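# Community detection with high-dimensional nodal information: the polynomial-time limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study community detection in a stochastic block model of bounded average degree whose nodes carry many covariates, few of which are relevant. Assuming the $k$-partite hypergraph planted clique conjecture, we show that polynomial-time algorithms gain nothing from the covariates below an explicit boundary. The boundary is that of Ingster, Donoho and Jin, rescaled by the information that the limiting tree carries about its root. For two symmetric communities, a simple algorithm detects the covariates everywhere above this boundary, so the computational threshold is exact, including its constant. We also determine the best polynomial-time clustering accuracy outside a window that closes as the polynomial dimension grows. In particular, with sufficiently strong covariates, communities are statistically recoverable at every edge signal, but efficiently recoverable exactly above the Kesten–Stigum threshold. The main tool is an average-case reduction that hides a sample from the network posterior inside a planted hypergraph.

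## 1. Introduction.

Network data often come with node attributes, such as the words of a document or the expression profile of a gene. Weng and Feng (2016) modeled the two sources jointly through the node-coupled stochastic block model (NSBM). For a fixed number of covariates and degrees growing faster than $\log n$, they proved that likelihood methods recover both the communities and the covariate effects. They left open what happens when the covariates are high-dimensional, and when the degrees are bounded. This paper treats the two questions together.

Much is now known at bounded degree. For two symmetric communities, the edges alone permit better-than-chance recovery exactly above the Kesten–Stigum threshold (Mossel, Neeman and Sly, 2015, 2018; Massoulié, 2014), as predicted by Decelle et al. (2011). If the nodes carry side information from a known symmetric channel, belief propagation is optimal (Mossel and Xu, 2016; Yu and Polyanskiy, 2022). For Gaussian covariates with a dense unknown mean and dimension proportional to $n$, the statistical threshold is known and is reached efficiently (Deshpande et al., 2018; Lu and Sen, 2023; Gong, Huang and Li, 2026). In all these settings, computation is not an obstacle.

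It becomes one when the relevant covariates must be found among many irrelevant ones. Without a network this is sparse clustering, whose computational gap has been studied through statistical queries, low-degree polynomials and reductions (Fan et al., 2018; Löffler, Wein and Bandeira, 2022; Brennan and Bresler, 2020). The closest work to ours is Azar and Nadler (2024), who give low-degree lower bounds when some labels are revealed. A network supplies a different kind of hint, under which the labels remain dependent.

Existing evidence that the Kesten–Stigum threshold limits efficient algorithms comes mainly from restricted classes of algorithms or from the low-degree conjecture (Hopkins and Steurer, 2017; Ding et al., 2025; Li, 2026). Reductions from planted clique apply to all efficient algorithms. For community detection, however, they concern denser graphs and locate thresholds only up to unbounded factors (Hajek, Wu and Xu, 2015; Brennan, Bresler and Huleihel, 2018; Brennan and Bresler, 2020).

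We give a reduction that works at bounded degree and loses no constant. Let $p$ be the number of covariates and $\theta$ the size of a relevant coefficient. Let $m\in[0,1]$ be the variance that the distant labels explain at the root of the limiting tree. We show that what matters to an efficient algorithm is the ratio
$$
\frac{m\,n\theta^2}{2\log p}.
$$
In other words, the network is worth $mn$ labeled nodes. For two symmetric communities, $m$ vanishes at and below the Kesten–Stigum threshold. That threshold, which is statistical for the edges alone, then becomes computational. As far as we know, this is the first reduction from a planted clique assumption that identifies it exactly in the standard bounded-degree block model with covariates. The lower bounds are conditional on that assumption; the upper bounds are unconditional.

The difficulty is that the reduction must produce labels that follow the exact posterior given the graph, while knowing no more about them than $m$ allows. Our idea is to start from a known posterior sample and run a local reversible dynamics whose random bits are hidden in the planted clique. Each final label depends on boundedly many hidden bits, and a hypergraph of bounded order can encode such functions.

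Section 2 describes the model and the hardness assumption. Section 3 states the results. Section 4 presents the reduction and the matching algorithm, and Section 5 discusses what remains open. The proofs are in the Appendix.

## 2. Network Modeling with Sparse Nodal Information.

### 2.1. The Model.

The labels $c_1,\dots,c_n\in[K]$ are i.i.d. with law $\pi$. Given the labels, the edges are independent with $P(A_{ij}=1\mid c)=\bar B_{c_ic_j}/n$. The covariates of node $i$ are
$$
x_i=\phi(c_i)\mu+z_i,\qquad z_i\sim N(0,I_p),
$$
where $\mu$ and the $z_i$ are independent of each other and of $(A,c)$. The fixed function $\phi$ has mean $0$ and variance $1$ under $\pi$. Given $\mu$, this is the NSBM with coefficients $\phi(a)\mu$ and intercepts.

We write $X_1,\dots,X_p\in\mathbb R^n$ for the columns of the covariate matrix $X$, and $f=(\phi(c_i))_{i\le n}$.

**Condition 1.** $K$, $\pi$ and the symmetric matrix $\bar B$ are fixed, and all entries of $\pi$ and $\bar B$ are positive.

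**Condition 2.** The entries of $\mu$ are i.i.d., equal to $0$ with probability $1-\epsilon$ and to each of $\pm\theta$ with probability $\epsilon/2$. For constants $\gamma>0$, $\alpha\in(1/2,1)$ and $\tau>0$,
$$
p=\lfloor n^\gamma\rfloor,\qquad \epsilon=p^{-\alpha+o(1)},\qquad n\theta^2=(2\tau+o(1))\log p .
$$

Let $S$ be the support of $\mu$. The total covariate signal per node is $h_n=E\|\mu\|^2=p\epsilon\theta^2$. We write $P_1$ for the law of the data, and $P_0$ for its law when $\mu=0$. The accuracy of an estimate $\hat c$ is
$$
\mathrm{Acc}(\hat c)=\max_{\varrho}\frac1n\sum_i \mathbb 1\{c_i=\varrho(\hat c_i)\},
$$
where $\varrho$ ranges over permutations of $[K]$.

In the *symmetric model*, $\pi$ is uniform and $\bar B_{ab}=d(1-\lambda+K\lambda\mathbb 1\{a=b\})$. The Kesten–Stigum threshold is $d\lambda^2=1$. For $K=2$ we use labels $\pm1$ and $\phi(c)=c$. This is Scenario (A) of Weng and Feng (2016), with bounded degree and sparse $\mu$.

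### 2.2. Information in the Edges.

Neighborhoods in the graph converge to a Galton–Watson tree $\mathcal T$. Its root has a label drawn from $\pi$. A node with label $a$ has independent Poisson$(\bar B_{ab}\pi_b)$ numbers of children with label $b$, for $b\in[K]$.

Let $q^{(t)}$ be the posterior law of the root label given $\mathcal T$ and all labels at depth at least $t$. This is a reverse martingale, and we call its limit $q^*$. Define
$$
m=E\Big(\sum_a\phi(a)q^*(a)\Big)^2,\qquad \omega_0=E\max_a q^*(a).
$$

In the symmetric two-community model, $m>0$ if and only if $d\lambda^2>1$ (Evans et al., 2000). There $\omega_0$ is the optimal accuracy from the edges alone, and it is attainable in polynomial time (Mossel, Neeman and Sly, 2016; Yu and Polyanskiy, 2022). For this model, define $\omega_h$ in the same way when every tree node also shows an independent $N(\sqrt h\,c,1)$ observation of its label $c$, and put $\omega_\infty=1$. Thus $\omega_h$ is the benchmark for an oracle that knows $\mu$.

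We also need the detection boundary of Ingster (1997) and Donoho and Jin (2004):
$$
\rho(\alpha)=\begin{cases}\alpha-1/2,&1/2<\alpha\le3/4,\\ (1-\sqrt{1-\alpha})^2,&3/4<\alpha<1.\end{cases}
$$

### 2.3. The Hardness Assumption.

Consider an $r$-uniform hypergraph on $k$ known parts, each with $L$ vertices. Under the *null* law, hyperedges are present independently with probability $1/2$. Under the *planted* law, one uniform vertex is chosen from each part, and all hyperedges among the chosen vertices are added. The chosen vertices form the *clique*.

**Condition 3.** Fix any $r\ge3$ and $\kappa\in(0,1)$. Let $L=n^{\Theta(1)}$ and $k=\lfloor L^{1-\kappa}\rfloor$. For every randomized test running in time polynomial in $n$, the difference between its acceptance probabilities under the two laws tends to zero.

This is the $k$-partite hypergraph planted clique conjecture of Brennan and Bresler (2020), used only for cliques polynomially smaller than the square root of the number of vertices. The recent refutation of the worst-case hyperclique hypothesis (Fischer, 2026) concerns fine-grained running times and does not bear on it.

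Algorithms may be randomized and know all parameters other than $c$ and $\mu$. As usual, real numbers are read to polynomial precision. We suppress the rounding, which changes the laws below by $o(1)$ in total variation.

## 3. Computational and Statistical Limits.

### 3.1. Limits of Polynomial-Time Methods.

Our main result holds for any number of communities and any connectivity matrix.

**Theorem 1.** *Assume Conditions 1, 2 and 3, and suppose $\tau m<\rho(\alpha)$.*

*(i) Every polynomial-time test $\psi(A,X)$ satisfies $P_1(\psi=1)-P_0(\psi=1)\to0$.*

*(ii) Every polynomial-time estimator $\hat c(A,X)$ satisfies $\limsup_n E\,\mathrm{Acc}(\hat c)\le\omega_0$.*

*(iii) Suppose also that $\liminf h_n>0$. Every polynomial-time selection $\hat S(A,X)$ of $O(p\epsilon)$ covariates satisfies $|\hat S\cap S|/(p\epsilon)\to0$ in probability.*

Below the boundary, an efficient method cannot tell the covariates from noise, use them for clustering, or select them. When $m=0$, this holds for every $\tau$.

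### 3.2. Matching Guarantees for Two Communities.

**Theorem 2.** *Consider the symmetric two-community model under Conditions 1 and 2.*

*(i) If $\tau m>\rho(\alpha)$, some polynomial-time test satisfies $P_0(\psi=1)+P_1(\psi=0)\to0$.*

*(ii) Suppose $\tau m>(1+\sqrt{1-\alpha})^2$ and $h_n\to h\in(0,\infty]$. For every $\delta>0$, some polynomial-time algorithm outputs $\hat\mu$ and $\hat c$ such that, with probability tending to one, $\hat\mu=\pm\mu$ and $\mathrm{Acc}(\hat c)\ge\omega_h-\delta$.*

Parts (i) of Theorems 1 and 2 show that $\tau m=\rho(\alpha)$ is the exact computational threshold for detection, for every $d$, $\lambda$, $\gamma$ and $\alpha$.

For clustering, take $h_n\to h\in(0,\infty)$, which forces $\alpha=1-1/\gamma$, and let $\gamma\ge4$. Then:

- if $\sqrt{\tau m}<1-\gamma^{-1/2}$, the best polynomial-time accuracy is the edge-only value $\omega_0$;
- if $\sqrt{\tau m}>1+\gamma^{-1/2}$, polynomial time suffices to reach the oracle value $\omega_h$.

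For large $\gamma$, the covariates therefore pass from useless to fully usable near $m\,n\theta^2=2\log p$.

### 3.3. The Kesten–Stigum Threshold as a Computational Threshold.

The obstruction in Theorem 1 is computational. Exhaustive search succeeds under a condition that does not involve $m$.

**Theorem 3.** *Assume Conditions 1 and 2 and $h_n\to h\in(0,\infty]$. Put $\chi_h=1-\sqrt{2\log(2K)/h}$, and suppose $\chi_h>\tau^{-1/2}$. There is an estimator $\hat c(X)$ such that*
$$
\frac{|\langle\phi(\hat c),f\rangle|}{\|\phi(\hat c)\|\,\|f\|}\ge\chi_h-o_P(1).
$$

For two symmetric communities we always have $m\le1-e^{-d}$, because isolated nodes carry no information. So for every $(d,\lambda)$ we can choose $\alpha$ near $1$, $h=\infty$ and $1<\tau<\rho(\alpha)/m$. Exhaustive search then labels almost every node correctly, while polynomial-time methods stay at $\omega_0<1$.

Say that *weak recovery* holds if $\liminf E\,\mathrm{Acc}(\hat c)>1/K$.

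**Corollary 1.** *Consider the symmetric model with $K=2$, or $K=3$, or $K=4$ and $\lambda>0$. Assume Condition 3 and the hypotheses of Theorem 3. Then weak recovery is statistically possible for every $(d,\lambda)$. It is possible in polynomial time if and only if $d\lambda^2>1$.*

**Remark 1.** The cases $K=3$ and $K=4$ use the non-reconstruction theorems in the preprints OpenAI (2026a, b). The case $K=2$ and Theorems 1–3 do not.

## 4. The Reduction and the Matching Algorithm.

### 4.1. Scrambling the Posterior.

A *window system of order $R$* consists of at most $Rn$ bits and at most $Rn$ sets of bits $W_v$, called windows. Each window contains at most $R$ bits, and each bit lies in at most $R$ windows. Bits take values in $\{\pm1\}$.

**Proposition 1.** *Assume Condition 1 and fix $\delta>0$. There are a constant $R$ and a randomized polynomial-time procedure with the following properties. It outputs a graph $A$ from the block model, a window system $(W_v)_{v\le n}$ of order $R$, and maps $\mathsf c_v:\{\pm1\}^{W_v}\to[K]$.*

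*(a) Given $A$ and the windows, for every fixed assignment $\zeta$ of the bits, $(\mathsf c_v(\zeta))_{v\le n}$ has the posterior law $P(c\in\cdot\mid A)$.*

*(b) Let $\bar q_v$ be the law of $\mathsf c_v(\zeta)$ for uniform $\zeta$, with the maps held fixed. Put $\bar f_v=\sum_a\phi(a)\bar q_v(a)$. With probability at least $1-\delta-o(1)$,*
$$
\frac1n\|\bar f\|^2\le m+\delta,\qquad \frac1n\sum_v\max_a\bar q_v(a)\le\omega_0+\delta. \tag{1}
$$

Part (a) is exact. Part (b) says that someone who knows the maps but not the bits predicts the labels essentially no better than the tree allows.

### 4.2. Encoding Local Functions in a Hypergraph.

**Proposition 2.** *Fix $R\ge2$ and $\gamma,\eta>0$. There are $r,\kappa,L$ as in Condition 3, a number $\vartheta\ge n^{-1/2+\Omega(1)}$, and a randomized polynomial-time map with the following inputs:*

- *a hypergraph as in Section 2.3;*
- *a window system of order $R$, with functions $F_v:\{\pm1\}^{W_v}\to[-1,1]$ of mean zero under uniform bits;*
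- *probabilities $\epsilon_1,\dots,\epsilon_p$, where $p\le n^\gamma$ and $\sum_j\epsilon_j^2\le n^{-\eta}$.*

*It outputs vectors $y_1,\dots,y_p$ indexed by the windows. The following statements hold up to total variation $o(1)$, uniformly over the last two inputs.*

*Under the null law, the $y_j$ are i.i.d. standard Gaussian. Under the planted law,*
$$
y_j=I_j\,\vartheta\,(F_v(\zeta))_v+Z_j .
$$
*Here $\zeta$, the $I_j\sim\mathrm{Bernoulli}(\epsilon_j)$ and the standard Gaussian vectors $Z_j$ are all independent. The law of $\zeta$ depends only on the windows.*

The proof builds on the rejection kernels of Ma and Wu (2015) and Brennan, Bresler and Huleihel (2018). It also uses the rotations of Brennan and Bresler (2020), and tensor unfolding as in Zhang and Xia (2018).

### 4.3. The Reduction.

We split the signal as $f=\bar f+(f-\bar f)$. The reduction knows the first part and plants it directly. The hypergraph supplies the second. The constant $\eta$ is chosen in the proof of Theorem 1.

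**Algorithm 1** (from a hypergraph to a network with covariates).

(a) Run Proposition 1. Abort if (1) fails.

(b) Draw $u_1,\dots,u_p$ independently from
$$
(1-\epsilon)N(0,I_n)+\epsilon N\big(\theta\bar f/\sqrt{1-\delta},\,I_n\big).
$$
Let $\epsilon_j$ be the posterior probability of the second component given $u_j$. Abort if $\sum_j\epsilon_j^2>n^{-\eta}$.

(c) Enlarge $R$ and run Proposition 2 with these $\epsilon_j$ and three groups of functions:
$$
\frac{\phi(\mathsf c_v)-\bar f_v}{2\max|\phi|}\ \ (v\le n),\qquad
\mathbb 1\{\mathsf c_v=a\}-\bar q_v(a)\ \ (v\le n,\ a\le K),\qquad \zeta_*,
$$
where $\zeta_*$ is one new bit. Call the corresponding parts of the $j$th output $y_j'$, $(y_{j,v,a})_{v,a}$ and $y_{j,*}$.

(d) Put $t_0=2\max|\phi|\,\theta/(\vartheta\sqrt\delta)$, which tends to zero. Set $\tilde y_j=t_0y'_j+\sqrt{1-t_0^2}\,Z'_j$ with fresh standard Gaussian $Z_j'$. With independent uniform signs, output $A$ and
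$$
X_j=\pm\big(\sqrt{1-\delta}\,u_j+\sqrt\delta\,\tilde y_j\big).
$$

The last two groups in (c) are held out. They convert an estimator into a test, as held-out data do in Hopkins and Steurer (2017) and Ding et al. (2025).

### 4.4. Screening with the Network.

**Algorithm 2** (two symmetric communities).

(a) From $A$ alone, compute the estimate $\hat f$ of Lemma 3. Set $s_j=\langle\hat f,X_j\rangle/\|\hat f\|$.

(b) To test, count the $|s_j|$ that exceed a threshold.

(c) To select, set $\hat\mu_j=\theta\,\mathrm{sign}(s_j)\,\mathbb 1\{|s_j|>\sqrt{2(1+\delta)\log p}\}$.

(d) To cluster, run belief propagation to a fixed depth, with node observations $\langle x_i,\hat\mu\rangle/\|\hat\mu\|$.

## 5. Discussion.

We have identified when an efficient method can use high-dimensional nodal information in a bounded-degree network. Several questions are not settled here.

1. The detection threshold for two symmetric communities is exact, but the clustering threshold is located only within a window. Its relative width is of order $\gamma^{-1/2}$.
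2. For fixed $h$, Theorem 1 concerns about $n/\log n$ relevant covariates. Below the Kesten–Stigum threshold we expect hardness down to $n^{1/2+o(1)}$. Our windows would then have unbounded size.
3. For general block models, tree reconstruction can exceed what belief propagation extracts from the edges. Theorem 1 remains valid but need not be sharp. It does not prove the conjectured hardness of recovery from the edges alone when $K\ge5$.
4. We have not determined the exact statistical threshold, nor replaced Condition 3 by the planted clique conjecture for graphs.

## Appendix

***Notations and Preliminaries.*** The letter $C$ denotes constants that do not depend on $n$, and "whp" means with probability tending to one. Put $d_a=\sum_b\bar B_{ab}\pi_b$. We use four known results.

(F1) For fixed $t$, the empirical law of the labeled depth-$t$ neighborhoods converges in probability to the law of the first $t$ levels of $\mathcal T$ (Bollobás, Janson and Riordan, 2007).

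(F2) Consider $N'$ draws from an urn with $N$ balls of two colors. The color sequences with and without replacement differ by at most $4N'/N$ in total variation (Diaconis and Freedman, 1980).

(F3) In the symmetric two-community model with $d\lambda^2>1$, there are $\chi_0>0$ and a polynomial-time $\tilde c(A)\in\{\pm1\}^n$ with $|\langle\tilde c,c\rangle|\ge\chi_0n$ whp (Massoulié, 2014; Mossel, Neeman and Sly, 2018).

(F4) On the tree of that model, let every node be observed through a symmetric channel, possibly trivial. The recursion for the law of the root log-likelihood ratio has at most one nontrivial symmetric fixed point. When it exists, the recursion converges to it from every nontrivial symmetric initial law (Yu and Polyanskiy, 2022, Theorem 1).

We next construct the dynamics. The posterior is
$$
P(c\mid A)\propto G(c)\prod_{i<j:\,A_{ij}=1}\frac{\bar B_{c_ic_j}}{1-\bar B_{c_ic_j}/n},
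\qquad G(c)=\prod_i\pi_{c_i}\prod_{i<j}\Big(1-\frac{\bar B_{c_ic_j}}n\Big).
$$
The factor $G$ depends only on the label counts. To *rearrange* a node set $D$ is to resample its labels from the posterior, given the labels outside $D$ and the label counts inside $D$. Since $G$ cancels, this operation reads only the labels on $\bar D$, the union of $D$ and its neighbors.

Fix integers $t,M,\Delta$, and let $N$ be the number of isolated nodes. By (F1), $N\ge\frac n2e^{-\max_a d_a}$ whp. If this fails, we declare no node regular.

Otherwise, list the isolated nodes in uniformly random order as $w_0,\dots,w_{N-1}$, and set
$$
O_v=\{w_{(vM+i)\bmod N}:0\le i<M\}.
$$
Call $v$ *regular* if all nodes within distance $t$ of $v$ have degree at most $\Delta$. For regular $v$, let $D_v$ be the union of $O_v$ and the ball of radius $t-1$ around $v$. The isolated nodes serve as a reservoir of labels, which makes the constraint on the counts harmless.

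Let $q_v=q_v(c)$ be the law of the label of $v$ after rearranging $D_v$. If $v$ is not regular, let $q_v$ be the point mass at $c_v$. Below, $\Phi$ stands for either of the convex Lipschitz functions
$$
q\mapsto\Big(\sum_a\phi(a)q(a)\Big)^2,\qquad q\mapsto\max_aq(a).
$$

**Lemma 1.** *For every $\delta>0$, there are $t,M,\Delta$ such that, for both choices of $\Phi$, the average $Q_\Phi(c)=n^{-1}\sum_v\Phi(q_v(c))$ converges in probability to a constant at most $E\Phi(q^*)+\delta$.*

*Proof.* By (F1), the label frequencies among isolated nodes converge to $\tilde\pi_a\propto\pi_ae^{-d_a}$. The reservoirs of two uniformly chosen nodes are disjoint whp. Their labels are therefore asymptotically i.i.d. from $\tilde\pi$, independently of the two neighborhoods. By (F1) and Chebyshev's inequality, $Q_\Phi$ converges to its expectation in the limiting model. That model consists of $\mathcal T$ and $M$ independent labels from $\tilde\pi$.

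In this model, condition on the first $t$ levels of the tree and on the labels at depth $t$. The labels at depth less than $t$ and the $M$ extra labels then have joint law proportional to
$$
\prod_u\pi_{c_u}e^{-d_{c_u}}\prod_{\text{edges }uw}\bar B_{c_uc_w}.
$$
Conditioning also on their combined counts makes the first product constant. What remains is the limit of the rearrangement law. So for a regular root, the limit of $q_v$ is the posterior $q^{(t,M)}$ of the root label under this conditioning.

The combined count vector is the count vector of the tree nodes plus an independent multinomial$(M,\tilde\pi)$ vector. Shifting a multinomial vector by a fixed integer vector of sum zero changes its law by $o(1)$ in total variation as $M\to\infty$. Thus the combined counts are asymptotically independent of the tree labels, and $q^{(t,M)}\to q^{(t)}$ in $L^1$.

Since $q^{(t)}\to q^*$, it suffices to choose $t$ large, then $M$ large, and then $\Delta$ so large that the root is regular with probability close to one. $\square$

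***Proof of Proposition 1.*** Sample $(A,c^0)$ from the block model. Construct the sets $D_v$ using Lemma 1, with $\delta/2$ in place of $\delta$.

*Step 1: the dynamics.* The sets $\bar D_v$ have bounded size, and each node lies in boundedly many of them. Greedy coloring therefore splits the regular nodes into a bounded number $J$ of classes, such that the $\bar D_v$ within a class are disjoint.

*Round $j$* rearranges all $D_v$ in class $j$ independently. Condition on $A$ and on the sets and classes. The Markov operator $\mathsf P_j$ of round $j$ is the conditional expectation given the labels outside these sets and the counts inside each. Hence it is an orthogonal projection in $L^2(P(\cdot\mid A))$. Put
$$
\Pi=\mathsf P_1\cdots\mathsf P_J\mathsf P_J\cdots\mathsf P_1,\qquad 0\preceq\Pi\preceq I.
$$
Our dynamics is the sequence of $2JT$ rounds given by $\Pi^T$, started at $c^0$.

We use the telescoping estimate familiar from alternating projections (Halperin, 1962). For a function $g$, set $g_0=g$ and $g_i=\mathsf P_ig_{i-1}$. Then
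$$
\langle g,(I-\Pi)g\rangle=\|g\|^2-\|g_J\|^2=\sum_{i\le J}\|g_{i-1}-g_i\|^2 .
$$
Since $g_j$ lies in the range of $\mathsf P_j$,
$$
\|(I-\mathsf P_j)g\|^2\le\|g-g_j\|^2\le J\langle g,(I-\Pi)g\rangle.
$$
Apply this with $\Pi^Tg$ in place of $g$, and use $x^{2T}(1-x)\le1/(2T)$ on $[0,1]$. Taking adjoints gives
$$
\|\Pi^T(I-\mathsf P_j)\|_{\rm op}\le\sqrt{J/(2T)} .
$$
If $v$ is in class $j$, then $\mathsf P_j\mathbb 1\{c_v=a\}=q_v(a)$. Therefore
$$
\big\|\Pi^T\mathbb 1\{c_v=a\}-\Pi^Tq_v(a)\big\|_{L^2}\le\sqrt{J/(2T)} . \tag{2}
$$
The left side vanishes for nodes that are not regular.

*Step 2: the hidden bits.* Give each rearrangement its own $b$ bits $\zeta_1,\dots,\zeta_b$ and its own uniform variable $U^0\in[0,1)$. Perform it by applying the inverse distribution function to
$$
U=U^0+\sum_{l\le b}2^{-l}\,\frac{1+\zeta_l}2\pmod 1 .
$$
The procedure samples and fixes all the $U^0$. Let $\mathsf c_v(\zeta)$ be the final label of $v$.

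For each fixed $\zeta$, the variables $U$ are i.i.d. uniform and independent of $c^0$. Stationarity then gives (a).

In one round, a new label depends on boundedly many old labels, and an old label affects boundedly many new ones. So $\mathsf c_v$ depends on at most $N_1$ rearrangements, and each rearrangement affects at most $N_1$ final labels. These dependencies are determined by the sets and classes alone, and the constant $N_1$ does not depend on $b$. Let $W_v$ consist of the bits of the rearrangements on which $\mathsf c_v$ depends. This is a window system of bounded order.

Now fix $c^0$ and the $U^0$, and let $\zeta$ be uniform. Each $U$ is uniform on a shifted grid of mesh $2^{-b}$. Each rearrangement of a set $D$ is therefore within $K^{|D|}2^{-b}$ of its exact law in total variation. Coupling the at most $N_1$ relevant rearrangements in order gives
$$
\big|\bar q_v(a)-(\Pi^T\mathbb 1\{c_v=a\})(c^0)\big|\le CN_12^{-b}. \tag{3}
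$$

*Step 3: the bound.* By (2), (3) and Jensen's inequality for the Markov operator $\Pi^T$,
$$
\frac1n\sum_v\Phi(\bar q_v)\le(\Pi^TQ_\Phi)(c^0)+\mathcal E,
\qquad E|\mathcal E|\le C\big(\sqrt{J/T}+N_12^{-b}\big).
$$
The operator $\Pi^T$ fixes constants and contracts $L^1$. So $(\Pi^TQ_\Phi)(c^0)$ has the same limit in probability as $Q_\Phi$. Choose $T$, and then $b$, so that $E|\mathcal E|\le\delta^2/8$. Lemma 1 and Markov's inequality give (b). $\square$

***Proof of Proposition 2.*** Set
$$
c_1=\min\Big\{\frac\eta6,\frac1{5R}\Big\},\quad
\ell^*=\Big\lceil\frac{3\gamma}{c_1}\Big\rceil,\quad
r=R+\ell^*,\quad
\kappa=\min\Big\{\frac1{8r},\frac\eta{6\gamma}\Big\}.
$$
Let $L$ be the largest power of two not exceeding $n^{c_1}$. Put $k=\lfloor L^{1-\kappa}\rfloor$ and $\vartheta^2=\sqrt L/n$. Reserve three groups of $k_1=\lfloor k/3\rfloor$ parts, called row, column and padding parts.

All vertex sets below have at most one vertex in each part. We describe the planted case. Under the null law the same computations apply with every mean equal to zero.

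*Step 1: Gaussian variables.* Let $\nu=1/\log n$. Let $G_1$ be $N(\nu,1)$ conditioned on its likelihood ratio to $N(0,1)$ being at most $3/2$. The excluded event has probability $e^{-\Omega(\log^2n)}$. Hence $G_0=2N(0,1)-G_1$ is a probability law, and both laws can be sampled by rejection.

Replace each hyperedge indicator $i\in\{0,1\}$ by an independent draw from $G_i$. Up to total variation $o(1)$, we obtain independent unit-variance Gaussians. Their mean is $\nu$ on hyperedges inside the clique and $0$ elsewhere.

*Step 2: padding.* An *address* is a set $\Gamma$ of vertices from column parts with $1\le|\Gamma|\le\ell^*$. Let $U$ be a set of vertices from row parts with $1\le|U|\le R$, and put $w=r-|U|-|\Gamma|$.

Sum the Gaussians over all completions of $U\cup\Gamma$ by $w$ padding vertices, and normalize to unit variance. There are $\binom{k_1}wL^w$ completions, of which $\binom{k_1}w$ use only clique vertices. If $U\cup\Gamma$ lies in the clique, the mean is
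$$
\nu\sqrt{\tbinom{k_1}w L^{-w}}\ \ge\ \nu_0:=L^{-\kappa r}
$$
for large $n$. Otherwise the mean is zero. Distinct pairs $(U,\Gamma)$ use disjoint hyperedges. After rescaling and adding noise, we have independent unit-variance Gaussians with means $\nu_0\mathbb 1\{U\cup\Gamma\subset\text{clique}\}$.

*Step 3: rotation.* Let $\mathsf H$ be an $L\times L$ Hadamard matrix, and let $v_i\in[L]$ be the clique vertex of row part $i$. Call a pair $(i,a)$ with $a\in[L]$ a *seed*, and give it the value $\xi_{(i,a)}=\mathsf H(a,v_i)\in\{\pm1\}$.

For each address and each set of $j\le R$ row parts, apply the orthogonal map $(\mathsf H/\sqrt L)^{\otimes j}$ to the corresponding array. This gives independent variables
$$
Y_\Gamma(\Sigma)\sim N\Big(\nu_0L^{-|\Sigma|/2}\,\mathbb 1\{\Gamma\subset\text{clique}\}\prod_{\sigma\in\Sigma}\xi_\sigma,\ 1\Big),
$$
one for each nonempty set $\Sigma$ of at most $R$ seeds from distinct parts.

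*Step 4: assigning seeds to bits.* Color the bits with $R^2+1$ colors so that bits in a common window get distinct colors. Allot to each color its own $k_2=\lfloor k_1/(R^2+1)\rfloor$ row parts. Give each bit $e$ an independent uniform seed $\sigma(e)$ from the parts of its color, and put $\zeta_e=\xi_{\sigma(e)}$. The seeds of a window lie in distinct parts, and the law of $\zeta$ depends only on the windows.

Expand $F_v(\zeta)=\sum_{\emptyset\ne V\subset W_v}\hat F_v(V)\prod_{e\in V}\zeta_e$. Define a matrix $\Theta$ by
$$
\Theta_{v,\sigma(V)}=\vartheta\,\nu_0^{-1}L^{|V|/2}\hat F_v(V),
$$
with all other entries zero. Each row has at most $2^R$ nonzero entries, and $|\hat F_v(V)|\le1$. By the Cauchy–Schwarz inequality,
$$
\|\Theta\|_{\rm op}^2\le2^R\vartheta^2\nu_0^{-2}\max_\Sigma L^{|\Sigma|}N_\Sigma,
\qquad N_\Sigma=\#\{v:\Sigma\subset\sigma(W_v)\}.
$$

Each indicator in $N_\Sigma$ has probability at most $(k_2L)^{-|\Sigma|}$ and is independent of all but $R^2$ of the indicators. Hence $N_\Sigma$ has mean at most $\bar N_\Sigma=Rn(k_2L)^{-|\Sigma|}$ and variance at most $R^2\bar N_\Sigma$. There are at most $R(kL)^R$ sets $\Sigma$. By Chebyshev's inequality, $N_\Sigma\le2\bar N_\Sigma$ for all of them, except with probability $CL^{4R}/n=o(1)$. On this event,
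$$
\|\Theta\|_{\rm op}^2\le Cn\vartheta^2L^{2\kappa r}/k_2\le CL^{1/2+2\kappa r+\kappa-1}\le CL^{-1/8}.
$$

We may therefore form $y_\Gamma=\Theta Y_\Gamma+(I-\Theta\Theta^T)^{1/2}Z_\Gamma$ with fresh standard Gaussian $Z_\Gamma$. Given the clique and $\sigma$, these vectors are independent over addresses, and
$$
y_\Gamma\sim N\big(\mathbb 1\{\Gamma\subset\text{clique}\}\,\vartheta\,(F_v(\zeta))_v,\ I\big).
$$

*Step 5: assigning addresses to columns.* If $\epsilon_j<n^{-2\gamma}$, let $y_j$ be fresh noise. This costs at most $n^{-\gamma}$ in total variation overall.

For every other $j$, define $\ell_j$ by $L^{-\ell_j-1}<\epsilon_j\le L^{-\ell_j}$. Then $1\le\ell_j\le\ell^*$ and $L^{\ell_j}\le n^{2\gamma}$. At most $L^{2\ell+2}n^{-\eta}$ columns have $\ell_j=\ell$.

There are $\binom{k_1}\ell L^\ell\ge C^{-1}L^{(2-\kappa)\ell}$ addresses of size $\ell$, and exactly a fraction $L^{-\ell}$ of them lie in the clique. For each $\ell$ that occurs, the ratio of columns to addresses is at most
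$$
CL^{\kappa\ell+2}n^{-\eta}\le Cn^{2\gamma\kappa+2c_1-\eta}\le Cn^{-\eta/3}.
$$

Draw the addresses $\Gamma_j$, of sizes $\ell_j$, uniformly without replacement. By (F2), given the clique, the events $\{\Gamma_j\subset\text{clique}\}$ are within $o(1)$ of independent events of probabilities $L^{-\ell_j}$. Finally, set $y_j=y_{\Gamma_j}$ with probability $\epsilon_jL^{\ell_j}$, and let $y_j$ be fresh noise otherwise. This gives the stated law. All arrays have polynomial size, because $r$ is constant. $\square$

**Lemma 2.** *Fix $0<\tau'<\rho(\alpha)$, and let $\|g\|^2\le2\tau'\log p$. Let $u\sim(1-\epsilon)N(0,I)+\epsilon N(g,I)$, and let $\hat\epsilon$ be the posterior probability of the second component. There is $\eta>0$, depending only on $(\tau',\alpha,\gamma)$, such that $pE\hat\epsilon^2\le n^{-2\eta}$ for large $n$. Moreover, $p$ independent copies of $u$ are within $o(1)$ of standard Gaussian vectors in total variation.*

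*Proof.* Let $\Lambda$ be the likelihood ratio of $N(g,I)$ to $N(0,I)$, and let $E_g$ denote expectation under $N(g,I)$. For $x\in(0,1]$ we have $\hat\epsilon\le(2\epsilon\Lambda)^x$. Hence
$$
pE\hat\epsilon^2=p\epsilon E_g\hat\epsilon\le2p\epsilon^{1+x}e^{x(1+x)\|g\|^2/2}\le p^{1-(1+x)\alpha+x(1+x)\tau'+o(1)} .
$$
If $\alpha\le3/4$, take $x=1$. The exponent is then $2(\tau'-\rho(\alpha))+o(1)$.

Otherwise put $y=\sqrt{1-\alpha}$ and $x=y/(1-y)$. The exponent is then $y(\tau'/\rho(\alpha)-1)+o(1)$. Both limits are negative.

The density of $N(0,I)$ with respect to the mixture is $(1-\hat\epsilon)/(1-\epsilon)$. Since $|1-\sqrt z|\le|1-z|$, the squared Hellinger distance is at most
$$
E(\hat\epsilon-\epsilon)^2/(1-\epsilon)^2\le4E\hat\epsilon^2=o(1/p).
$$
Tensorization completes the proof. $\square$

***Proof of Theorem 1.*** Take any $\delta>0$ small enough that
$$
\tau(m+\delta)/(1-\delta)<\tau'<\rho(\alpha)
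$$
for some $\tau'$. On the event (1), Lemma 2 applies to $g=\theta\bar f/\sqrt{1-\delta}$. Run Algorithm 1 with the $\eta$ of that lemma. By Markov's inequality it aborts with probability at most $\delta+o(1)$. All tests below accept the null when it aborts.

*The planted case.* Consider the ideal experiment that never aborts and in which step (c) has exactly the law stated in Proposition 2. Unless the algorithm aborts, it can be coupled to agree with this experiment, except with probability $o(1)$.

Put $c_v=\mathsf c_v(\zeta)$. Given $A$ and the windows, $\zeta$ is independent of the maps $\mathsf c_v$. By Proposition 1(a), $(A,c)$ follows the block model.

Now condition on step (a) and on $\zeta$. Each $u_j$ is drawn from the mixture, and $I_j$ is drawn from its posterior. So the pairs $(I_j,u_j)$ are i.i.d., with
$$
I_j\sim\mathrm{Bernoulli}(\epsilon),\qquad u_j\mid I_j\sim N\big(I_j\theta\bar f/\sqrt{1-\delta},\,I_n\big).
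$$
Given these pairs, the $\tilde y_j$ are independent with law $N(I_j\theta(f-\bar f)/\sqrt\delta,\,I_n)$. Consequently
$$
X_j=\mu_jf+N(0,I_n),\qquad \mu_j=\pm\theta I_j .
$$
Thus $(A,c,\mu,X)$ has exactly the law of the model. The noise in the held-out coordinates is independent of it.

*The null case.* Up to total variation $o(1)$, the $\tilde y_j$ and the held-out coordinates are independent noise. On the event (1), so are the $u_j$, by Lemma 2. Hence $(A,X)$ is within $\delta+o(1)$ of $P_0$.

*Part (i).* Apply $\psi$ to the output of Algorithm 1. Condition 3 gives
$$
\limsup_n|P_1(\psi=1)-P_0(\psi=1)|\le2\delta .
$$
Since $\delta$ was arbitrary, (i) follows.

*Part (ii).* Suppose $E\,\mathrm{Acc}(\hat c)\ge\omega_0+4\delta_0$ for infinitely many $n$, where $\delta_0>0$. For these $n$, the event $\mathrm{Acc}(\hat c)\ge\omega_0+2\delta_0$ has probability at least $2\delta_0$. Take $\delta\le\delta_0/2$, compute $\hat c$ from the output of Algorithm 1, and reject the null if
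$$
\max_{j,\varrho}\ \frac1{\sqrt n}\sum_vy_{j,v,\varrho(\hat c_v)}>\log n .
$$
The noise in each of these $p\,K!$ statistics is standard Gaussian. So under the null, the test rejects with probability $o(1)$.

Under the planted law, suppose that (1) holds and $\mathrm{Acc}(\hat c)\ge\omega_0+2\delta_0$. For the optimal permutation,
$$
\sum_v\big[\mathbb 1\{c_v=\varrho(\hat c_v)\}-\bar q_v(\varrho(\hat c_v))\big]\ge(2\delta_0-\delta)n\ge\delta_0n .
$$
Some $I_j$ equals one whp. The corresponding statistic has signal at least $\delta_0\vartheta\sqrt n=n^{\Omega(1)}$. The test therefore rejects with probability at least $2\delta_0-\delta-o(1)$ along the subsequence. This contradicts Condition 3.

*Part (iii).* Suppose $|\hat S|\le Cp\epsilon$, and that $|\hat S\cap S|\ge\delta_0p\epsilon$ with probability at least $\delta_0$ for infinitely many $n$. Take $\delta\le\delta_0/2$, and reject if
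$$
\Big|\sum_{j\in\hat S}y_{j,*}\Big|>\sqrt{p\epsilon}\,\log n .
$$
The noise has variance at most $Cp\epsilon$, so the null rejection probability is $o(1)$.

Under the planted law the signal is $\vartheta|\hat S\cap S|$. Since $\liminf h_n>0$, we have $p\epsilon\ge n/(C\log n)$, and hence $\vartheta\sqrt{p\epsilon}\ge n^{\Omega(1)}$. The test rejects with probability at least $\delta_0/2-o(1)$ along the subsequence, again contradicting Condition 3. $\square$

The next lemma is a squared-correlation form of the optimal recovery theorem of Mossel, Neeman and Sly (2016) and Yu and Polyanskiy (2022). Its proof follows their strategy.

**Lemma 3.** *In the symmetric two-community model with $d\lambda^2>1$, for every $\delta>0$ there is a polynomial-time $\hat f(A)\ne0$ such that $\langle\hat f,c\rangle^2\ge(m-\delta)\,n\|\hat f\|^2$ whp.*

*Proof.* Set aside each edge independently with a small probability $\delta_1$, chosen so that $d'=(1-\delta_1)d$ satisfies $d'\lambda^2>1$. Apply (F3) to the remaining graph $A'$. Put $\chi=\langle\tilde c,c\rangle/n$ and $\bar c=n^{-1}\sum_v\tilde c_v$. Replacing $c$ by $-c$ if necessary, we have $\chi\ge\chi_0$ whp.

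Orient the set-aside edges at random. Let $o_v=\tilde c_w$ for a uniform out-neighbor $w$ of $v$, and let $o_v=0$ if there is none. Given $(c,A',\tilde c)$, any bounded number of the $o_v$ are asymptotically independent, with
$$
P(o_v\ne0)=1-e^{-\delta_1d/2}+o(1),\qquad E(o_v\mid o_v\neq0)=\bar c+\lambda\chi c_v+o(1).
$$
The average of $\tilde c_v\tilde c_w$ over the set-aside edges is $\bar c^2+\lambda\chi^2+o_P(1)$. So the parameters of this channel can be estimated consistently.

Let $\hat f_v$ be the tree posterior mean of $c_v$, computed with the estimated channel from the $o_w$ at distance $t$ from $v$ in $A'$. Set it to zero if that ball is not a tree. On each finite tree, this quantity is continuous in the channel parameters. By (F1), both $\langle\hat f,c\rangle/n$ and $\|\hat f\|^2/n$ are within $o_P(1)$ of the second moment of the posterior mean on the tree of mean degree $d'$.

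A nonzero $o_v$ can be randomized into a sign with conditional mean $\chi_0(o_v-\bar c)/(2\chi)$. This turns the channel into a fixed nontrivial symmetric one, with bias $\lambda\chi_0/2$ when not erased. Randomization can only lower the second moment. By (F4), the second moment is therefore at least $m(d')-\delta/4$ for a sufficiently large fixed $t$.

Finally, $m(d')$ is nondecreasing in $d'$. As $d'\uparrow d$, any weak limit of the fixed points is thus nontrivial. By continuity of the recursion it is a fixed point at $d$. Uniqueness in (F4) gives $m(d')\to m(d)$, and we take $\delta_1$ small. $\square$

***Proof of Theorem 2.*** In both parts $m>0$, so Lemma 3 applies. Choose $\tau'<\tau m$ above the relevant boundary. Given $(A,c,\hat f)$, the statistics of Algorithm 2 are independent, with
$$
s_j=(\mu_j/\theta)\,w+N(0,1),\qquad w=\theta\langle\hat f,c\rangle/\|\hat f\|.
$$
By Lemma 3, $w^2\ge2\tau'\log p$ whp.

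*Part (i).* Put $\upsilon=\min\{4\tau',1\}$, and count the $j$ with $|s_j|>\sqrt{2\upsilon\log p}$. Under $P_0$, the mean and variance of this count are at most $2p^{1-\upsilon}$. Reject if the count exceeds its null mean by $p^{(1-\upsilon)/2}\log p$. By Chebyshev's inequality the level tends to zero.

Under $P_1$ the mean increases by at least $p^{e+o(1)}$, where
$$
e=1-\alpha-(\sqrt\upsilon-\sqrt{\tau'})_+^2 .
$$
The variance is at most the mean, so the power tends to one provided $e>(1-\upsilon)/2$. For $\tau'<1/4$ this reads $\tau'>\alpha-1/2$. For $\tau'\ge1/4$ it reads $\sqrt{\tau'}>1-\sqrt{1-\alpha}$. In each case it follows from $\tau'>\rho(\alpha)$.

*Part (ii).* Reduce $\delta$ until $\sqrt{\tau'}>\sqrt{1+\delta}+\sqrt{1-\alpha+\delta}$. Whp all $p$ noise variables are smaller than $\sqrt{2(1+\delta)\log p}$ in absolute value, and those indexed by $S$ are smaller than $\sqrt{2(1-\alpha+\delta)\log p}$. Hence $\hat\mu=\mathrm{sign}(w)\mu$ whp.

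On this event, the observations in step (d) equal $\|\mu\|c_i+N(0,1)$ up to a global sign. Also $\|\mu\|^2\to h$ in probability. If $h=\infty$, their signs already have accuracy tending to one.

If $h<\infty$, (F1) shows that the accuracy of depth-$t$ belief propagation converges to its value on the tree. By (F4), the tree recursions started with and without the boundary labels have the same limit. So this value tends to $\omega_h$ as $t\to\infty$. $\square$

***Proof of Theorem 3.*** Let $s=\lfloor p\epsilon\rfloor$. For $e\in[K]^n$ with $\phi(e)\ne0$, let $\mathcal L(e)$ be the sum of the $s$ largest values of $|\langle X_j,\phi(e)\rangle|/\|\phi(e)\|$. Let $\hat c$ maximize $\mathcal L$, and let $\chi(e)$ be the absolute normalized inner product of $\phi(e)$ and $f$.

Condition on $(c,\mu)$ and put $w=\theta\|f\|$. Whp $|S|\sim s$, $w^2\sim2\tau\log p$ and $sw^2\sim nh_n$.

The sum of the $s$ largest of any numbers $b_j$ is at most $st+\sum_j(b_j-t)_+$, for every $t$. Taking $t=\max\{\chi(e)w,\sqrt{2\log p}\}$ gives
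$$
E\mathcal L(e)\le s\max\{\chi(e)w,\sqrt{2\log p}\}+|S|+2 .
$$
Summing over relevant columns gives $E\mathcal L(c)\ge\min\{s,|S|\}\,w$.

Each $\mathcal L(e)$ is a $\sqrt s$-Lipschitz function of the Gaussian noise. By Gaussian concentration and a union bound, whp no $\mathcal L(e)$ exceeds its mean by more than $\sqrt{2sn\log(2K)}$. Also $\mathcal L(c)\ge(1-o(1))sw$ whp. Dividing $\mathcal L(\hat c)\ge\mathcal L(c)$ by $sw$ yields
$$
\max\{\chi(\hat c),\tau^{-1/2}\}\ge\chi_h-o(1).
$$
Since $\chi_h>\tau^{-1/2}$, the claim follows. $\square$

***Proof of Corollary 1.*** Theorem 3 keeps the confusion table of $(\hat c,c)$ a positive distance from the product of its margins. For uniform $\pi$, the average accuracy over permutations is $1/K$, and this distance forces some permutation to exceed it by a constant. So weak recovery is statistically possible.

If $d\lambda^2>1$, it is possible in polynomial time from $A$ alone, by (F3) and Abbe and Sandon (2018).

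If $d\lambda^2\le1$, the root of the Poisson tree is asymptotically independent of the distant labels. This is due to Evans et al. (2000) for $K=2$, OpenAI (2026a) for $K=3$, and OpenAI (2026b) for $K=4$ with $\lambda>0$. Hence $q^*=\pi$, $m=0$ and $\omega_0=1/K$. Theorem 1(ii) applies. $\square$
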